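\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\delbar}{\overline{\partial}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Un}{U}

\newtheorem{theorem}{Theorem}[section]
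\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Ergodicity of the monodromy of families of curves on compact character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Sigma$ be a closed surface of genus $g\geq 2$ and $K$ a compact connected semisimple Lie group. We prove that the monodromy group of every non-isotrivial algebraic family of curves of genus $g$ acts ergodically on each component of $\Hom(\pi_1(\Sigma),K)/K$. To do so we attach to every non-constant $L^2$ function on such a component a bounded energy functional on Teichm\"uller space, and we use Higgs bundles to show that it is strictly plurisubharmonic. It follows that all lattice Veech groups act ergodically, that the lift of the Teichm\"uller flow to the bundle of character varieties is mixing over every ergodic $\SL(2,\R)$-invariant probability measure, and that every non-isotrivial family has Zariski dense monodromy orbits in the complex character variety.
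\end{abstract}

\section{Introduction}\label{sec:introduction}

Let $\Sigma$ be a closed oriented surface of genus $g \geq 2$ and let $K$ be a non-trivial compact connected semisimple Lie group. Fix a connected component $\cR$ of the character variety $\Hom(\pi_1(\Sigma),K)/K$. The Atiyah--Bott--Goldman symplectic form defines a finite measure on $\cR$ that is invariant under the mapping class group $\Mod(\Sigma)$. By an \emph{algebraic family of curves} we mean a smooth projective morphism $\mathcal{C}\to B$, with connected fibres of genus $g$, onto a connected smooth complex quasi-projective variety. Its \emph{monodromy group} is the image of $\pi_1(B)\to\Mod(\Sigma)$. The family is \emph{isotrivial} if all of its fibres are isomorphic. In that case the monodromy group is finite, so it is not ergodic on $\cR$. We show that this is the only obstruction.

\begin{theorem}\label{thm:main}
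The monodromy group of every non-isotrivial algebraic family of curves of genus $g\geq 2$ acts ergodically on $\cR$. Moreover, the action is weakly mixing.
\end{theorem}

For the full mapping class group, ergodicity is due to Goldman \cite{Gol97} when $K=\SU(2)$ and to Pickrell and Xia \cite{PX} in general. The question of which subgroups remain ergodic goes back to Goldman's problem list \cite{Gol06}. Funar and March\'e \cite{FM} treated the Johnson kernel for $\SU(2)$, and Bouilly \cite{Bou} treated the Torelli group. These proofs rely on a large supply of Dehn twists or multitwists, which the monodromy group of a family need not have. There are also negative results in nearby settings. Brown \cite{Bro} found non-ergodic pseudo-Anosov classes of the punctured torus, and Saadi \cite{Saa} found pairs of filling multitwists that preserve a rational function on the $\SU(2)$ representation variety in genus two.

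The problem of deciding which algebraic families have large monodromy on character varieties was taken up by Katzarkov, Pantev and Simpson \cite{KPS}. They found Zariski dense orbits in complex character varieties for certain families, notably Lefschetz pencils of sufficiently high degree. The same problem arises in Teichm\"uller dynamics. Forni and Goldman \cite{FG} lifted the Teichm\"uller flow to the flat bundle with fibre $\cR$ and proved mixing over the strata. For Teichm\"uller curves one has to understand the action of a Veech group on $\cR$, and particular Veech groups have recently been studied from the infinitesimal point of view in \cite{FGLM}. We know of no earlier ergodicity theorem that covers all Teichm\"uller curves, or all families over a compact base, even for $K=\SU(2)$.

We deduce Theorem~\ref{thm:main} from a statement about the Teichm\"uller space $\cT(\Sigma)$. Each $X\in\cT(\Sigma)$ determines a K\"ahler metric on the regular part of $\cR$. For a real function $f\in L^2(\cR)$ we define the \emph{energy}
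\begin{equation}\label{eq:energy}
E_f(X)=\inf_u \int_{\cR} |du|_X^2+(u-f)^2,
\end{equation}
where $u$ ranges over the smooth real functions with compact support in the regular part. Taking $u=0$ shows that $0\leq E_f\leq \int_\cR f^2$.

\begin{theorem}\label{thm:strict}
If $f\in L^2(\cR)$ is not almost everywhere constant, then $E_f\colon\cT(\Sigma)\to\R$ is real analytic and strictly plurisubharmonic.
\end{theorem}

The plan of the proof comes from the work of Slegers \cite{Sle}. Toledo \cite{Tol} showed that the energy of equivariant harmonic maps is plurisubharmonic on $\cT(\Sigma)$. Slegers wrote the equality case as an equation $\delbar\nu=\pm\mu\phi$, for a Beltrami differential $\mu$ and a Higgs field $\phi$, and used the form of $\phi$ for Hitchin representations to conclude that $[\mu]=0$. We prove an inequality of Toledo's type for $E_f$ and arrive at the same equation, in which the Higgs field is now the differential of the minimiser $u$. This Higgs field has no explicit form, so we study the equation on the whole moduli space of bundles at once. It says that $u$ is constant along a certain holomorphic distribution. By applying Bott's partial connection \cite{Bot} on the fibres of the Hitchin fibration, we show that this distribution is bracket generating whenever $[\mu]\neq0$.

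Some further ideas have precedents. To\v{s}i\'c \cite{Tos} related Toledo's equality case to the Hitchin fibration. The passage from Theorem~\ref{thm:strict} to Theorem~\ref{thm:main} is modelled on Griffiths' proof of the theorem of the fixed part \cite{Gri}. When $K$ is replaced by a circle and $f$ is a Fourier mode, the plurisubharmonicity of $E_f$ follows from the plurisuperharmonicity of a reciprocal energy, a property studied by Kim, Wan and Zhang \cite{KWZ}.

We draw three corollaries. Every lattice Veech group is weakly mixing on $\cR$ (Corollary~\ref{cor:veech}). The theorem of Forni and Goldman holds over every ergodic $\SL(2,\R)$-invariant probability measure (Corollary~\ref{cor:flow}). Zariski dense monodromy orbits exist for every non-isotrivial family and every complex semisimple group (Corollary~\ref{cor:zariski}).

Section~\ref{sec:NS} collects what we need about moduli spaces of bundles and the Hitchin fibration. The Levi form of $E_f$ is computed in Section~\ref{sec:psh}. Section~\ref{sec:proof} treats the equality case and contains the proofs of the two theorems and of the corollaries.

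\section{Narasimhan--Seshadri correspondence}\label{sec:NS}

Let $G$ be the complexification of $K$ and let $\kk\subset\g$ be the Lie algebras. We write $(\cdot,\cdot)$ for minus the Killing form, and a bar for conjugation with respect to $\kk$. A representation $\rho\colon\pi_1(\Sigma)\to K$ determines flat bundles $\kk_\rho\subset\g_\rho$ over $\Sigma$.

The \emph{regular part} $R\subset\cR$ consists of the representations whose image in the adjoint group of $K$ has trivial centraliser. It is a manifold with $T_\rho R=H^1(\Sigma,\kk_\rho)$ and symplectic form $\omega(\alpha,\beta)=\int_\Sigma(\alpha\wedge\beta)$, see \cite{AB,Gol84}. The measure on $\cR$ is the symplectic volume of $R$. We use $\omega$ to identify $T^*_\rho R$ with $H^1(\Sigma,\kk_\rho)$ as well.

Fix $X\in\cT(\Sigma)$ and let $K_X$ be its canonical bundle. A representation $\rho$ determines a holomorphic principal $G$-bundle $P$ on $X$. By the theorems of Narasimhan--Seshadri \cite{NS} and Ramanathan \cite{Ram75,Ram96}, this identifies $\cR$ with the moduli space of semistable $G$-bundles of a fixed topological type, which is an irreducible projective variety. The subset $R$ becomes a non-empty smooth Zariski open set. In particular $R$ is connected. In the Hodge decomposition
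\begin{equation}\label{eq:hodge}
H^1(\Sigma,\g_\rho)=H^0(X,K_X\otimes\ad P)\oplus H^1(X,\ad P)
\end{equation}
the first summand is the holomorphic cotangent space of $R$ and the second is the holomorphic tangent space. Elements of the first summand are called \emph{Higgs fields}.

For $\g_\rho$-valued forms $a\,dz$ and $a\,d\bar z$ we use the norm $\|\cdot\|^2=\int_X|a|^2\,dx\,dy$, where $|a|^2=(a,\bar a)$, and we write $\langle\cdot,\cdot\rangle$ for the corresponding Hermitian product. Cohomology classes are measured through their harmonic representatives. A real class $v$ is represented by $\phi+\bar\phi$ for a unique Higgs field $\phi$, and we set
\[
|v|_X=\|\phi\|.
\]
This is the norm used in \eqref{eq:energy}. If $w$ is a complex function on $R$, then the two components of $dw$ in \eqref{eq:hodge} are $\partial w$ and $\delbar w$. Thus the value of $\partial w$ at each point of $R$ is a Higgs field.

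\begin{lemma}\label{lem:stokes}
For every $w\in C_c^\infty(R,\C)$ we have $\int_R\|\partial w\|^2=\int_R\|\delbar w\|^2$.
\end{lemma}
\begin{proof}
The difference of the integrands is a constant multiple of $\omega(dw,d\bar w)$, which is a Poisson bracket. The integral of a Poisson bracket of compactly supported functions vanishes by Stokes' theorem.
\end{proof}

A smooth Beltrami differential $\mu$ represents a class in $H^1(X,K_X^{-1})=T_X\cT(\Sigma)$. Cup product with this class defines
\[
\theta_\mu\colon H^0(X,K_X\otimes\ad P)\to H^1(X,\ad P),\qquad \theta_\mu\phi=[\mu\phi].
\]
So $\theta_\mu\phi=0$ if and only if $\delbar\nu=\mu\phi$ for some smooth section $\nu$ of $\ad P$. As $P$ varies we obtain a morphism of algebraic vector bundles $\theta_\mu\colon T^*R\to TR$. It is symmetric, because $\theta_\mu\phi$ pairs with a Higgs field $\psi$ as $\mu$ pairs with the quadratic differential $(\phi,\psi)$. This tensor also appears in Hitchin's projectively flat connection \cite{Hit90}.

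\subsection{Hitchin fibration}\label{sec:hitchin}

In this subsection $G$ is simple and adjoint. We call the case $g=2$, $G=\PSL(2,\C)$ \emph{exceptional}. We define a smooth quasi-projective variety $N$ and a moduli space $M$ of Higgs bundles as follows.
\begin{itemize}
\item Outside the exceptional case, $N=R$ and $M$ is the moduli space of semistable $G$-Higgs bundles $(P,\phi)$ of the given topological type.
\item In the exceptional case, $N$ is the moduli space of semistable rank two vector bundles with a fixed determinant, of degree $0$ or $1$ according to the topological type. A dense open subset of $N$ is a finite unramified cover of $R$. We let $M$ be the moduli space of stable Higgs bundles with this determinant and with trace free Higgs field.
\end{itemize}
Let $N^s\subset N$ be the stable locus and let $n=\dim N$. Then $T^*N^s$ is a dense open subset of $M$. We denote by $p$ the map to $N$ that forgets the Higgs field. Its domain is $T^*N$ outside the exceptional case. In the exceptional case its domain is the open subset of $M$ where the underlying bundle is semistable.

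Evaluating homogeneous generators of the invariant polynomials of $\g$ on the Higgs field gives the Hitchin fibration
\[
h\colon M\to \bigoplus_i H^0(X,K_X^{d_i})\cong\C^n,
\]
whose first component is $(\phi,\phi)\in H^0(X,K_X^2)$. We use the following theorem of Hitchin \cite{Hit87} and Faltings \cite{Fal}: a general fibre $A$ of $h$ is an abelian variety of dimension $n$, and the Hamiltonian vector field on $T^*N^s$ of any linear function of $h$ is tangent to $A$ and extends to a translation invariant vector field on $A$.

The next lemma gathers three standard properties of these spaces.

\begin{lemma}\label{lem:moduli}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The vector space $\Pic(N)\otimes\Q$ has dimension at most one.
\item For $k\geq1$ the bundle $(T^*N)^{\otimes k}$ has no non-zero section.
\item Let $Z\subset N$ be Zariski closed of codimension at least two and let $A$ be a general fibre of $h$. Then the complement of $A\cap p^{-1}(N\setminus Z)$ in $A$ has codimension at least two.
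\end{enumerate}
\end{lemma}
\begin{proof}
For (c) it suffices to show that $M\setminus p^{-1}(N\setminus Z)$ has dimension at most $2n-2$, since such a set meets a general fibre of $h$ in dimension at most $n-2$.

Suppose first that we are not in the exceptional case. Then $N$ is the locus of stable bundles without automorphisms in a component $\Bun$ of the smooth stack of $G$-bundles. The complement of $N$ in $\Bun$ and the complement of $T^*N$ in $M$ both have codimension at least two (\cite[Theorem II.6]{Fal}, and \cite{BH12} for the locus of bundles with automorphisms). The second fact gives (c). The Picard group of $\Bun$ has rank one \cite{BLS,BH10} and surjects onto $\Pic(N)$, which gives (a).

For (b) we use Hecke curves, as in \cite{NR78}. Fix $x\in X$ and a coordinate $z$ centred at $x$. Let $Y$ be the stack of bundles in $\Bun$ with a reduction to a Borel subgroup at $x$. The map $Y\to\Bun$ is smooth, with flag varieties as fibres. Enlarging the Iwahori subgroup to the parahoric subgroup of the affine simple root makes $Y$ a $\PP^1$-bundle over another smooth stack. The tangent line to a fibre of this $\PP^1$-bundle maps to the span of the class $[e/z]\in H^1(X,\ad P)$, where $e\in(\ad P)_x$ is a highest root vector for the reduction.

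The preimage of $\Bun\setminus N$ has codimension at least two in $Y$, so a general fibre $C\cong\PP^1$ maps into $N$. The bundle $TY|_C$ is an extension of a trivial bundle by $\cO(2)$. Hence it is globally generated, and so is its quotient $TN|_C$. Now let $\tau$ be a section of $(T^*N)^{\otimes k}$. Contracting its first factor with the tangent direction of $C$ gives a section of $(T^*N)^{\otimes(k-1)}|_C\otimes\cO(-2)$, which must vanish. By continuity, the contraction of $\tau$ with $[e/z]$ vanishes for every $P\in N$, every $x\in X$ and every long root vector $e\in(\ad P)_x$. Long root vectors span $\g$, so a Higgs field that annihilates all these classes is zero. By Serre duality the classes span $H^1(X,\ad P)$, and therefore $\tau=0$.

In the exceptional case $N$ is either $\PP^3$ or a smooth intersection of two quadrics in $\PP^5$ \cite{NR69}. Both are smooth projective rational varieties with Picard group $\Z$, so (a) and (b) hold. For (c) we count parameters. Stable Higgs bundles have only scalar automorphisms, so those with a given underlying bundle $W$ form a family of dimension at most
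\[
h^0(K_X\otimes\End_0W)-h^0(\End_0W)=3.
\]
Since $2n-2=4$, it is enough to check that the bundles $W$ occurring in $M\setminus p^{-1}(N\setminus Z)$ depend on at most one parameter.

If $W$ is unstable with destabilising line bundle $L$, then stability of the Higgs bundle provides a non-zero section of $K_X\otimes\Hom(L,W/L)$. This line bundle has degree at most one. So $L$ depends on at most one parameter, and $h^1(\Hom(W/L,L))=1$ by Serre duality. Each $L$ thus gives at most two bundles $W$. If $W$ is strictly semistable, then (taking the determinant trivial) it is an extension of $L^{-1}$ by $L$ with $\deg L=0$. Here $h^1(L^2)=1$, unless $L^2$ is trivial, in which case $h^1(L^2)=2$. Hence sixteen points of $N$ represent a one-parameter family of bundles and all other points represent finitely many. As $\dim Z\leq1$, this proves (c).
\end{proof}

\section{Plurisubharmonicity}\label{sec:psh}

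The norm $|v|_X$ and the energy $E_f(X)$ are both obtained by minimising a quadratic functional. We compute their variations with the same elementary lemma.

Let $H$ be a real Hilbert space with inner product $Q$. We extend $Q$ to a Hermitian product on $H\otimes\C$ and abbreviate $Q(w,w)$ to $Q(w)$. Consider functionals
\[
F_t(\eta)=Q_t(\eta)-2\lambda_t(\eta)+c_t,\qquad \eta\in H,
\]
where the bounded quadratic form $Q_t$, the bounded linear form $\lambda_t$ and the number $c_t$ are given by norm convergent power series in $t,\bar t$ for $t\in\C^k$ near $0$. Assume that $Q_0=Q$ and $\lambda_0=0$.

\begin{lemma}\label{lem:minimum}
Near $0$ the function $m(t)=\min_H F_t$ is given by a convergent power series. Its radius of convergence and its coefficients are controlled by bounds for the given series alone. If $k=1$ and $\lambda_t=2\re Q(tw,\cdot)+O(|t|^2)$ with $w\in H\otimes\C$, then at $t=0$
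\[
\partial_t m=\partial_tc,\qquad \partial_t\partial_{\bar t}m=\partial_t\partial_{\bar t}c-2Q(w).
\]
\end{lemma}
\begin{proof}
Write $Q_t(\eta)=Q(S_t\eta,\eta)$ with $S_t$ self-adjoint, and $\lambda_t=Q(\ell_t,\cdot)$. Then $m(t)=c_t-Q(S_t^{-1}\ell_t,\ell_t)$, and the Neumann series for $S_t^{-1}$ gives the first two statements. Under the last hypothesis $\ell_t=tw+\overline{tw}+O(|t|^2)$. Hence
\[
m(t)=c_t-2|t|^2Q(w)-2\re\big(t^2Q(w,\bar w)\big)+O(|t|^3).\qedhere
\]
\end{proof}

For a smooth Beltrami differential $\mu$ with $\sup|\mu|<1$, let $X_\mu$ be the Riemann surface whose $(1,0)$-forms are the multiples of $dz+\mu\,d\bar z$. If $\mu_1,\dots,\mu_{3g-3}$ represent a basis of $H^1(X,K_X^{-1})$, then $t\mapsto X_{\sum t_i\mu_i}$ is a holomorphic chart of $\cT(\Sigma)$ centred at $X$. The formulas in the next lemma are the twisted version of the usual variational formulas for the Hodge norm (compare \cite{For}). What matters for us is that the estimates are uniform on the possibly non-compact manifold $R$.

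\begin{lemma}\label{lem:hodgenorm}
In the above chart the squared norm of $v\in H^1(\Sigma,\kk_\rho)$ is a power series in $t,\bar t$. Its coefficients of degree $j$ are quadratic forms in $v$ bounded by $C^{j}|v|_X^2$, with $C$ independent of $\rho\in R$. If $v=[\phi+\bar\phi]$, then for every $\mu$ we have at $t=0$
\[
\partial_t|v|^2_{X_{t\mu}}=-\langle\theta_\mu\phi,\bar\phi\rangle,\qquad
\partial_t\partial_{\bar t}|v|^2_{X_{t\mu}}=2\|\theta_\mu\phi\|^2 .
\]
\end{lemma}
\begin{proof}
The $(1,0)$-part on $X_\mu$ of a real form $a\,dz+\bar a\,d\bar z$ is
\[
\frac{a-\bar\mu\bar a}{1-|\mu|^2}\,(dz+\mu\,d\bar z).
\]
Harmonic forms minimise the norm in their cohomology class. So
\begin{equation}\label{eq:beltrami}
|v|^2_{X_\mu}=\min_\eta\int_X\frac{|\bar a-\mu a|^2}{1-|\mu|^2}\,dx\,dy,\qquad a\,dz=\phi+\partial\eta,
\end{equation}
where $\eta$ ranges over the space of $W^{1,2}$ sections of $\kk_\rho$. As $\kk_\rho$ has no flat sections, this is a Hilbert space for $Q(\eta)=\|\delbar\eta\|^2$. Stokes' theorem gives $\|\partial\eta\|=\|\delbar\eta\|$ for complex sections, so the Hermitian extension of $Q$ is given by the same formula. If $|v|_X=1$, then the functional in \eqref{eq:beltrami} is a power series in $t,\bar t$ whose bounds depend only on the numbers $\sup|\mu_i|$. The first claim now follows from Lemma~\ref{lem:minimum}.

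Along the line $X_{t\mu}$ we have
\begin{align*}
c_t&=\|\phi\|^2-2\re\langle t\mu\phi,\bar\phi\rangle+2|t|^2\|\mu\phi\|^2+O(|t|^3),\\
\lambda_t(\eta)&=2\re\langle t\mu\phi,\delbar\eta\rangle+O(|t|^2).
\end{align*}
Consider the Hodge decomposition $\mu\phi=\theta_\mu\phi+\delbar\nu$. Then Lemma~\ref{lem:minimum} applies with $w=\nu$, and the formulas follow because $\|\mu\phi\|^2-\|\delbar\nu\|^2=\|\theta_\mu\phi\|^2$.
\end{proof}

From now on $H$ denotes the Sobolev space obtained by completing $C_c^\infty(R,\R)$ with respect to $\int_R|du|^2_X+u^2$. By \eqref{eq:beltrami} the norms for different $X$ are equivalent, so $H$ does not depend on $X$. By Lemma~\ref{lem:stokes}, the Hermitian extension of this inner product is
\begin{equation}\label{eq:Q}
Q(w,\eta)=\int_R\langle\delbar w,\delbar\eta\rangle+w\bar\eta .
\end{equation}
The infimum in \eqref{eq:energy} is attained at a unique $u\in H$, which is characterised by
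\begin{equation}\label{eq:euler}
Q(u,\eta)=\int_R f\eta\qquad\text{for all }\eta\in H.
\end{equation}

\begin{theorem}\label{thm:levi}
The function $E_f$ is real analytic. Let $u$ be the minimiser at $X$, let $\mu$ be a smooth Beltrami differential on $X$, and define $w\in H\otimes\C$ by
\begin{equation}\label{eq:w}
Q(w,\eta)=\int_R\langle\theta_\mu\partial u,\delbar\eta\rangle\qquad\text{for all }\eta\in H\otimes\C .
\end{equation}
Then
\begin{equation}\label{eq:levi}
\partial_t\partial_{\bar t}\big|_{t=0}\,E_f(X_{t\mu})=2\int_R\|\theta_\mu\partial u-\delbar w\|^2+|w|^2\ \geq\ 0 .
\end{equation}
If equality holds, then
\begin{equation}\label{eq:equality}
\theta_\mu\partial u=0\quad\text{almost everywhere on }R.
\end{equation}
\end{theorem}
\begin{proof}
The operator norm of $\theta_\mu$ is at most $\sup|\mu|$ at every point of $R$. So $w$ exists by the Riesz representation theorem.

Let $X_t$ be the point of $\cT(\Sigma)$ with coordinate $t$. Then $E_f(X_t)$ is the minimum over $\eta\in H$ of
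\[
F_t(\eta)=\int_R|du+d\eta|^2_{X_t}+(u+\eta-f)^2 .
\]
The uniform bounds of Lemma~\ref{lem:hodgenorm} allow us to integrate its power series term by term. Hence $F_t$ has the form required in Lemma~\ref{lem:minimum}, with $\lambda_0=0$ by \eqref{eq:euler}. It follows that $E_f$ is real analytic.

Now take $X_t=X_{t\mu}$. By Lemma~\ref{lem:hodgenorm}, the part of $F_t(\eta)$ of first order in $t,\bar t$ is
\[
-2\re\ t\int_R\big\langle\theta_\mu\partial(u+\eta),\delbar(u+\eta)\big\rangle .
\]
Since $\theta_\mu$ is symmetric, the part of this expression that is linear in $\eta$ equals $-4\re Q(tw,\eta)$. Thus $\lambda_t=2\re Q(tw,\cdot)+O(|t|^2)$. Lemma~\ref{lem:hodgenorm} also gives $\partial_t\partial_{\bar t}c=2\int_R\|\theta_\mu\partial u\|^2$ for $c_t=F_t(0)$. Therefore Lemma~\ref{lem:minimum} yields
\[
\partial_t\partial_{\bar t}\big|_{t=0}\,E_f(X_{t\mu})=2\int_R\|\theta_\mu\partial u\|^2-2Q(w).
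\]
On the other hand, \eqref{eq:Q} and \eqref{eq:w} with $\eta=w$ give
\[
\int_R\|\theta_\mu\partial u-\delbar w\|^2+|w|^2=\int_R\|\theta_\mu\partial u\|^2-2Q(w)+Q(w).
\]
This proves \eqref{eq:levi}. If the integral in \eqref{eq:levi} vanishes, then $w=0$, and hence $\theta_\mu\partial u=\delbar w=0$.
\end{proof}

\section{Proof}\label{sec:proof}

Equation \eqref{eq:equality} says that at almost every point of $R$ the Higgs field $\phi=\partial u$ admits a solution of $\delbar\nu=\mu\phi$. This cannot be excluded one point at a time. For example, if $[\mu]$ is a Schiffer variation, then $\theta_\mu$ has rank at most $\dim G$ everywhere, while $\dim_\C R=(g-1)\dim G$. The following proposition shows that the kernel of $\theta_\mu$ nevertheless cannot contain the differential of a non-constant function.

\begin{proposition}\label{prop:brackets}
Suppose that $[\mu]\neq0$ in $H^1(X,K_X^{-1})$. Then the local holomorphic vector fields $\theta_\mu\psi$, with $\psi$ a local holomorphic one-form on $R$, and their iterated Lie brackets span $TR$ on a dense Zariski open set.
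\end{proposition}
\begin{proof}
The adjoint group of $G$ is a product of simple groups. The induced map from $R$ to the product of the corresponding regular parts is \'etale, and $\theta_\mu$ is the direct sum of the tensors of the factors. So we may assume that $G$ is simple and adjoint, and we may work on the variety $N$ of Section~\ref{sec:hitchin}.

Let $\cD\subset TN$ be the smallest saturated algebraic subsheaf that contains the image of $\theta_\mu$ over $N^s$ and is closed under brackets. At the generic point it is spanned by the vector fields in the statement. Outside a Zariski closed set $Z$ of codimension at least two, $\cD$ is a subbundle and defines a holomorphic foliation. Suppose that the codimension $q$ of this foliation is positive.

\emph{Step 1: a very ample line bundle that is flat along the leaves.}
Let $L=\det(TN/\cD)$, a line bundle on $N\setminus Z$. Its dual is a subbundle of $\Lambda^qT^*N$. If $L^k$ were trivial for some $k\geq1$, we would obtain a non-zero section of $(T^*N)^{\otimes qk}$ on $N\setminus Z$. It would extend across $Z$, contrary to Lemma~\ref{lem:moduli}(b). So $L$ has infinite order in $\Pic(N\setminus Z)=\Pic(N)$. Since $N$ is quasi-projective, Lemma~\ref{lem:moduli}(a) shows that $L^m$ is very ample for some $m\in\Z$.

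Foliation charts give local holomorphic trivialisations of $L$. The transition functions are Jacobians of changes of transverse coordinates, so they are constant along the leaves. The same is then true for $L^m$.

\emph{Step 2: restriction to a Hitchin fibre.}
Let $h_\mu(P,\phi)$ be half the pairing of $\theta_\mu\phi$ with $\phi$. Up to a non-zero constant this is the pairing of $[\mu]$ with the quadratic differential $(\phi,\phi)$. By Serre duality, $h_\mu$ is therefore a \emph{non-zero} linear function of $h$. Let $V$ be its Hamiltonian vector field. Hamilton's equations on $T^*N^s$ give
\begin{equation}\label{eq:hamilton}
dp(V)=\theta_\mu\phi\quad\text{at the point }(P,\phi).
\end{equation}

Choose a general fibre $A$ of $h$. Then $h_\mu$ is a non-zero constant on $A$, the set $A\cap T^*N^s$ is dense in $A$, and $V$ is a translation invariant vector field on $A$. By Lemma~\ref{lem:moduli}(c), the complement of $A^\circ=A\cap p^{-1}(N\setminus Z)$ has codimension at least two. The algebraic line bundle $p^*L^m$ on $A^\circ$ extends to a line bundle $\mathcal{L}$ on $A$, and its sections extend too.

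By \eqref{eq:hamilton} and continuity, $dp(V)$ lies in $\cD$ at every point of $A^\circ$. So $V$ annihilates the pullbacks of the transition functions from Step 1. Differentiating along $V$ in these trivialisations therefore defines an operator $\nabla_V$ on local holomorphic sections of $\mathcal{L}|_{A^\circ}$, with
\[
\nabla_V(\varphi s)=(V\varphi)s+\varphi\nabla_Vs .
\]
In a trivialisation of $\mathcal{L}$ near a point of $A\setminus A^\circ$ we have $\nabla_V=V+b$, with $b$ holomorphic on $A^\circ$. By Hartogs' theorem $b$ extends, so $\nabla_V$ is defined on all of $A$.

\emph{Step 3: the operator $\nabla_V$ acts on $H^0(A,\mathcal{L})$ as a scalar.}
Integrating $\nabla_V$ lifts the translation by $\zeta V$, for every $\zeta\in\C$, to a holomorphic bundle automorphism of $\mathcal{L}$. Pullback by this lift acts on $H^0(A,\mathcal{L})$ as $\exp(\zeta\nabla_V)$. Equip $\mathcal{L}$ with a Hermitian metric whose curvature is translation invariant. The pullback of this metric has the same curvature. As $A$ is compact, it is a constant multiple of the original metric. Hence $\exp(\zeta\nabla_V)$ is a scalar multiple of a unitary operator for the $L^2$ product on $H^0(A,\mathcal{L})$. Differentiating in the real and imaginary directions of $\zeta$, we find that the trace free parts of $\nabla_V$ and of $i\nabla_V$ are both skew-Hermitian. So the trace free part of $\nabla_V$ is zero.

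It follows that $V(s_1/s_2)=0$ for all non-zero $s_1,s_2\in H^0(A,\mathcal{L})$. We apply this to pullbacks of sections of the very ample bundle $L^m$ and obtain $dp(V)=0$ on $A^\circ$. By \eqref{eq:hamilton}, $\theta_\mu\phi=0$ on a dense subset of $A$. Then $h_\mu$ vanishes on $A$, which is a contradiction. Hence $q=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strict}]
By Theorem~\ref{thm:levi} the function $E_f$ is real analytic and plurisubharmonic. Suppose that its Levi form vanishes at $X$ on a non-zero tangent vector $[\mu]$. Then the minimiser $u$ at $X$ satisfies \eqref{eq:equality}. Since $\theta_\mu$ is symmetric, every local holomorphic vector field $\theta_\mu\psi$ annihilates $u$ in the sense of distributions. The same is then true of all iterated brackets of such vector fields. By Proposition~\ref{prop:brackets}, $\partial u=0$ on a dense Zariski open set, and so almost everywhere. Because $u$ is real, lies in $W^{1,2}_{\mathrm{loc}}(R)$ and $R$ is connected, $u$ is constant. Equation \eqref{eq:euler} now reads $\int_R(u-f)\eta=0$ for all $\eta\in H$. Hence $f=u$ is constant, contrary to the assumption.
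\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The definition of the energy is natural, in the sense that
\begin{equation}\label{eq:natural}
E_{f\circ\gamma^{-1}}(\gamma X)=E_f(X)\qquad\text{for all }\gamma\in\Mod(\Sigma).
\end{equation}
Let $\mathcal{C}\to B$ be a non-isotrivial family with monodromy group $\Gamma$. Its classifying map $\Phi\colon\widetilde B\to\cT(\Sigma)$ is holomorphic, equivariant and non-constant. Let $f$ be the indicator function of a $\Gamma$-invariant measurable subset of $\cR$. By \eqref{eq:natural}, $E_f\circ\Phi$ descends to a bounded plurisubharmonic function on $B$. Such a function extends plurisubharmonically to a smooth projective compactification of $B$, so it is constant by the maximum principle. Since $d\Phi$ is non-zero somewhere, $E_f$ is not strictly plurisubharmonic. By Theorem~\ref{thm:strict}, $f$ is almost everywhere constant. This proves ergodicity.

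The product $\cR\times\cR$ is a component of the character variety of $K\times K$. So the diagonal action on $\cR\times\cR$ is ergodic as well, which means that the action on $\cR$ is weakly mixing.
\end{proof}

A non-zero holomorphic quadratic differential $q$ on $X$ defines a singular flat metric. The pair $(X,q)$ is a \emph{Veech surface} if the derivatives of its orientation preserving affine automorphisms form a lattice in $\PSL(2,\R)$. All square-tiled surfaces are examples.

\begin{corollary}\label{cor:veech}
The group of orientation preserving affine automorphisms of a Veech surface of genus at least two is weakly mixing, and in particular ergodic, on $\cR$.
\end{corollary}
\begin{proof}
The automorphisms acting trivially on $H_1(\Sigma,\Z/3)$ form a torsion free subgroup of finite index. The quotient of the Teichm\"uller disc of $q$ by this subgroup is an algebraic curve. It carries a non-isotrivial family whose monodromy group is this subgroup.
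\end{proof}

Let $\cQ$ be the space of pairs $(X,q)$ with $X\in\cT(\Sigma)$ and $q$ a holomorphic quadratic differential of unit area. We write $X_q$ for the surface underlying $q$. The group $\SL(2,\R)$ acts on $\cQ$, and through the first factor it acts on the flat bundle $(\cQ\times\cR)/\Mod(\Sigma)$. An invariant probability measure $m$ on $\cQ/\Mod(\Sigma)$ and the normalised symplectic volume on the fibres together define an invariant probability measure $\widehat m$ on this bundle.

\begin{corollary}\label{cor:flow}
If $m$ is any ergodic $\SL(2,\R)$-invariant probability measure on $\cQ/\Mod(\Sigma)$, then $\widehat m$ is ergodic for $\SL(2,\R)$. The lifted Teichm\"uller geodesic flow and the lifted horocycle flow are mixing for $\widehat m$.
\end{corollary}
\begin{proof}
Take a bounded invariant real measurable function on the bundle. After changing it on a null set we may assume that it is strictly invariant. Its lift to $\cQ\times\cR$ is a measurable family of functions $f_q\in L^2(\cR)$ that is constant along $\SL(2,\R)$-orbits. The energy is jointly continuous in $f$ and $X$. So by \eqref{eq:natural}, $e(q)=E_{f_q}(X_q)$ is a bounded measurable function on $\cQ/\Mod(\Sigma)$.

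Let $a=\operatorname{diag}(2,1/2)$ and let $r_\vartheta$ be the rotation by $\vartheta$. As $\vartheta$ varies, $X_{ar_\vartheta q}$ moves at constant speed around a circle centred at $X_q$ in the Teichm\"uller disc of $q$. This disc is holomorphically embedded in $\cT(\Sigma)$, and $f_{ar_\vartheta q}=f_q$. Hence
\[
\frac1{2\pi}\int_0^{2\pi}e(ar_\vartheta q)\,d\vartheta\ \geq\ e(q),
\]
and by Theorem~\ref{thm:strict} the inequality is strict unless $f_q$ is constant. The two sides have the same integral because $m$ is invariant. So $f_q$ is constant for almost every $q$, and by ergodicity of $m$ this constant does not depend on $q$. Thus $\widehat m$ is ergodic. Mixing follows from the Howe--Moore theorem \cite{HM}.
\end{proof}

The same proof applies to abelian differentials. We finish with the complex character variety.

\begin{corollary}\label{cor:zariski}
Let $G$ be a connected complex semisimple group and let $\mathcal{X}$ be a connected component of $\Hom(\pi_1(\Sigma),G)/\!\!/G$. The monodromy group of every non-isotrivial algebraic family of curves has a Zariski dense orbit in $\mathcal{X}$, and every meromorphic function on $\mathcal{X}$ that it preserves is constant.
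\end{corollary}
\begin{proof}
The components of the complex character variety are irreducible and are indexed by the topological type \cite{Li}. So $\mathcal{X}$ contains a component $\cR$ for a maximal compact subgroup $K\subset G$, and $R$ is a totally real submanifold of maximal dimension in the smooth locus of $\mathcal{X}$. Consequently a proper analytic subset of $\mathcal{X}$ meets $R$ in a null set. By Theorem~\ref{thm:main} almost every orbit in $R$ is dense in $R$, and such an orbit is Zariski dense in $\mathcal{X}$. An invariant meromorphic function is defined almost everywhere on $R$ and is almost everywhere constant there. Hence it is constant on $\mathcal{X}$.
\end{proof}

\begin{remark}
For $\Un(n)$ the only further obstruction is abelian. The monodromy group $\Gamma$ is ergodic on the torus $\Hom(\pi_1(\Sigma),\Un(1))$ exactly when no non-zero vector of $H_1(\Sigma,\Z)$ has a finite $\Gamma$-orbit. The determinant shows that this condition is necessary for ergodicity on the $\Un(n)$ character variety. It is also sufficient. Indeed, that variety is a finite equivariant quotient of the product of the torus with the $\SU(n)$ character variety, and the product of an ergodic action with a weakly mixing one is ergodic. Under this condition the conclusions of Corollary~\ref{cor:zariski} hold for $\GL(n,\C)$, by the same proof.
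\end{remark}

\begin{thebibliography}{FGLM26}

\bibitem[AB83]{AB} M.~F. Atiyah and R.~Bott. The Yang--Mills equations over Riemann surfaces. \emph{Philos. Trans. Roy. Soc. London Ser. A} 308 (1983).

\bibitem[BH10]{BH10} I.~Biswas and N.~Hoffmann. The line bundles on moduli stacks of principal bundles on a curve. \emph{Doc. Math.} 15 (2010).

\bibitem[BH12]{BH12} I.~Biswas and N.~Hoffmann. Poincar\'e families of $G$-bundles on a curve. \emph{Math. Ann.} 352 (2012).

\bibitem[BLS98]{BLS} A.~Beauville, Y.~Laszlo and C.~Sorger. The Picard group of the moduli of $G$-bundles on a curve. \emph{Compositio Math.} 112 (1998).

\bibitem[Bot70]{Bot} R.~Bott. On a topological obstruction to integrability. In \emph{Global Analysis}, Proc. Sympos. Pure Math. 16, 1970.

\bibitem[Bou21]{Bou} Y.~Bouilly. \emph{Ergodic actions of Torelli groups on character varieties and pure modular groups on relative character varieties and topological dynamics of modular groups}. PhD thesis, Universit\'e de Strasbourg, 2021.

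\bibitem[Bro98]{Bro} R.~J. Brown. Anosov mapping class actions on the $\SU(2)$-representation variety of a punctured torus. \emph{Ergodic Theory Dynam. Systems} 18 (1998).

\bibitem[Fal93]{Fal} G.~Faltings. Stable $G$-bundles and projective connections. \emph{J. Algebraic Geom.} 2 (1993).

\bibitem[FG18]{FG} G.~Forni and W.~M. Goldman. Mixing flows on moduli spaces of flat bundles over surfaces. In \emph{Geometry and Physics}, vol.~II, Oxford University Press, 2018.

\bibitem[FGLM26]{FGLM} G.~Forni, W.~M. Goldman, S.~Lawton and C.~Matheus. Infinitesimal random dynamics of certain Veech groups on $\SU(2)$-character varieties. arXiv:2605.11298.

\bibitem[FM13]{FM} L.~Funar and J.~March\'e. The first Johnson subgroups act ergodically on $\SU_2$-character varieties. \emph{J. Differential Geom.} 95 (2013).

\bibitem[For02]{For} G.~Forni. Deviation of ergodic averages for area-preserving flows on surfaces of higher genus. \emph{Ann. of Math.} 155 (2002).

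\bibitem[Gol84]{Gol84} W.~M. Goldman. The symplectic nature of fundamental groups of surfaces. \emph{Adv. Math.} 54 (1984).

\bibitem[Gol97]{Gol97} W.~M. Goldman. Ergodic theory on moduli spaces. \emph{Ann. of Math.} 146 (1997).

\bibitem[Gol06]{Gol06} W.~M. Goldman. Mapping class group dynamics on surface group representations. In \emph{Problems on Mapping Class Groups and Related Topics}, Proc. Sympos. Pure Math. 74, 2006.

\bibitem[Gri70]{Gri} P.~A. Griffiths. Periods of integrals on algebraic manifolds, III. \emph{Publ. Math. IH\'ES} 38 (1970).

\bibitem[Hit87]{Hit87} N.~J. Hitchin. Stable bundles and integrable systems. \emph{Duke Math. J.} 54 (1987).

\bibitem[Hit90]{Hit90} N.~J. Hitchin. Flat connections and geometric quantization. \emph{Comm. Math. Phys.} 131 (1990).

\bibitem[HM79]{HM} R.~E. Howe and C.~C. Moore. Asymptotic properties of unitary representations. \emph{J. Funct. Anal.} 32 (1979).

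\bibitem[KPS03]{KPS} L.~Katzarkov, T.~Pantev and C.~Simpson. Density of monodromy actions on non-abelian cohomology. \emph{Adv. Math.} 179 (2003).

\bibitem[KWZ20]{KWZ} I.~Kim, X.~Wan and G.~Zhang. Plurisuperharmonicity of reciprocal energy function on Teichm\"uller space and Weil--Petersson metric. \emph{J. Math. Pures Appl.} 141 (2020).

\bibitem[Li93]{Li} J.~Li. The space of surface group representations. \emph{Manuscripta Math.} 78 (1993).

\bibitem[NR69]{NR69} M.~S. Narasimhan and S.~Ramanan. Moduli of vector bundles on a compact Riemann surface. \emph{Ann. of Math.} 89 (1969).

\bibitem[NR78]{NR78} M.~S. Narasimhan and S.~Ramanan. Geometry of Hecke cycles, I. In \emph{C.~P. Ramanujam: A Tribute}, Springer, 1978.

\bibitem[NS65]{NS} M.~S. Narasimhan and C.~S. Seshadri. Stable and unitary vector bundles on a compact Riemann surface. \emph{Ann. of Math.} 82 (1965).

\bibitem[PX02]{PX} D.~Pickrell and E.~Z. Xia. Ergodicity of mapping class group actions on representation varieties, I. Closed surfaces. \emph{Comment. Math. Helv.} 77 (2002).

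\bibitem[Ram75]{Ram75} A.~Ramanathan. Stable principal bundles on a compact Riemann surface. \emph{Math. Ann.} 213 (1975).

\bibitem[Ram96]{Ram96} A.~Ramanathan. Moduli for principal bundles over algebraic curves, I and II. \emph{Proc. Indian Acad. Sci. Math. Sci.} 106 (1996).

\bibitem[Saa24]{Saa} F.~Saadi. Non-ergodicity on the $\SU(2)$-character varieties. arXiv preprint, 2024.

\bibitem[Sle20]{Sle} I.~Slegers. Strict plurisubharmonicity of the energy on Teichm\"uller space associated to Hitchin representations. arXiv preprint, 2020.

\bibitem[Tol12]{Tol} D.~Toledo. Hermitian curvature and plurisubharmonicity of energy on Teichm\"uller space. \emph{Geom. Funct. Anal.} 22 (2012).

\bibitem[Tos24]{Tos} O.~To\v{s}i\'c. Non-strict plurisubharmonicity of energy on Teichm\"uller space. \emph{Int. Math. Res. Not.} (2024), no.~9.

\end{thebibliography}

\end{document}
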